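\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand\Cb{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\oQ{\overline{\mathbb{Q}}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Gm{\mathbb{G}_{\mathrm{m}}}
\newcommand\up[1]{{}^{*}#1}
\DeclareMathOperator\ld{ld}
\DeclareMathOperator\td{td}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\Lie{Lie}

\title[Generic solutions of exponential systems]{Generic solutions of
exponential systems on tori and abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that Schanuel's conjecture alone implies Zilber's strong
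  exponential-algebraic closedness for all subvarieties of
  $\Cb^{n}\times(\Cb^{\times})^{n}$ with dominant projection to $\Cb^{n}$. The
  dimension and the complex coefficients are arbitrary. This settles a problem
  studied by D'Aquino, Fornasiero and Terzo, including the case of iterated
  exponentials.

  For a complex abelian variety we prove the same statement and more: under the
  analogue of Schanuel's conjecture, exponential-algebraic closedness implies
  its strong form. Both results rest on an unconditional Diophantine theorem,
  proved with heights for tori, and with unlikely intersections and $p$-adic
  logarithms for abelian varieties.
\end{abstract}

\maketitle

\section{The problem}

Zilber's conjectural description of the complex exponential field
\cite{Zilber} has two unproved ingredients. The first is Schanuel's conjecture.
The second says that every reasonable system of exponential equations has a
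solution, and indeed a solution that is generic over any given finitely
generated field. Bays and Kirby \cite{BK} developed the same picture for the
exponential maps of abelian varieties. Finding a solution is a problem of
analysis, whereas genericity is a problem of arithmetic. We are concerned with
whether genericity already follows from Schanuel's conjecture.

Let $G$ be either $\Gm$ or a complex abelian variety. By a \emph{group} we mean
a connected subquotient of a power of $G$. All groups and all homomorphisms
between them are defined over the algebraic closure $k_{G}$ of a finitely
generated field. For a group $B$ put $TB=\Lie B\times B$, with coordinates
$(z,y)$, and let homomorphisms act on both factors. An \emph{exponential point}
is a point $(z,\exp z)$. For $z\in\Lie B$, let $\langle z\rangle$ be the
smallest connected algebraic subgroup whose Lie algebra contains $z$. We use
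Schanuel's conjecture only in the following weakened form, where $\td$ denotes
transcendence degree: there is a constant $c_{G}$ such that
\begin{equation}
  \td(z,\exp z/k_{G})\geq\dim\langle z\rangle-c_{G}
  \quad\text{for all $B$ and all }z\in\Lie B.\tag{S}\label{eq:S}
\end{equation}
For $G=\Gm$, $k_{G}=\oQ$ and $c_{G}=0$ this is the usual conjecture.

A \emph{system} is an irreducible subvariety $V\subseteq TB$ with
$\dim V=\dim B>0$. It is \emph{rotund} if $\dim\pi(V)\geq\dim\pi(B)$ for every
quotient $\pi$ of $B$. It is \emph{free} if, for every non-zero homomorphism
$\varphi$ from $B$ to a group, neither $\varphi(z)$ nor $\varphi(y)$ is constant
on $V$. It is \emph{dominant} if its projection to $\Lie B$ is Zariski dense.
Dominant systems are rotund.

\begin{conjecture}[Strong exponential-algebraic closedness \cite{Zilber,BK}]
  \label{conj:main}Let $V$ be a free and rotund system defined over a finitely
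  generated field $k$. Then $V$ has an exponential point $x$ with
  $\td(x/k)=\dim V$.
\end{conjecture}

\emph{Exponential-algebraic closedness} is the weaker assertion that the
exponential points of every such $V$ are Zariski dense.

For $B=\Gm$, Conjecture~\ref{conj:main} was deduced from Schanuel's conjecture
by Marker \cite{Marker} when the coefficients are algebraic, and by Mantova
\cite{Mantova} in general. In higher dimension, Brownawell and Masser \cite{BM}
showed that dominant systems have solutions. D'Aquino, Fornasiero and Terzo
obtained generic solutions from Schanuel's conjecture for certain equations with
iterated exponentials \cite{DFT18}, and for systems that are defined over $\oQ$
and project dominantly to both factors \cite{DFT21}. We treat all dominant
systems.

\begin{thm}
  \label{thm:torus}Let $G=\Gm$. If \eqref{eq:S} holds, then
  Conjecture~\ref{conj:main} is true for every free dominant system.
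\end{thm}

Write $e_{0}(z)=z$ and $e_{j+1}(z)=\exp(e_{j}(z))$.

\begin{cor}
  \label{cor:iterated}Assume Schanuel's conjecture. Let $k\subset\Cb$ be a
  finitely generated field, let $n\geq1$, and let $f\in k[x_{0},\dots,x_{n}]$ be
  irreducible over $\Cb$ and involve both $x_{0}$ and $x_{n}$. Then there is
  $z\in\Cb$ with $f(e_{0}(z),\dots,e_{n}(z))=0$ and
  $\td(e_{0}(z),\dots,e_{n}(z)/k)=n$.
\end{cor}

For abelian varieties we can deal with arbitrary systems.

\begin{thm}
  \label{thm:abelian}Let $G$ be a complex abelian variety satisfying
  \eqref{eq:S}. Then Conjecture~\ref{conj:main} is true for every free dominant
  system. If exponential-algebraic closedness holds for $G$, then
  Conjecture~\ref{conj:main} is true in full.
\end{thm}

For example, Bays and Kirby \cite[Thm.~1.6]{BK} show that $\Cb$, with the
Weierstrass function of an elliptic curve over a number field, satisfies their
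uncountably categorical axioms exactly when Schanuel's conjecture for that
function and strong closedness both hold. By Theorem~\ref{thm:abelian}, the word
``strong'' can be deleted.

Both theorems are deduced from an unconditional statement. Call a free system
\emph{minimal} if $\dim\pi(V)>\dim\pi(B)$ whenever $0<\dim\pi(B)<\dim B$. For
$b\in\Lie B_{0}$, where $B_{0}$ is another group, put
$\ld(z/b)=\dim\langle z,b\rangle-\dim\langle b\rangle$. For tori this is the
relative $\Q$-linear dimension. Let $k\supseteq k_{G}$ be the algebraic closure
of a finitely generated field over which $V$, $b$ and $\exp b$ are defined. We
call an exponential point $x=(z,y)$ of $V$ \emph{exceptional} for $(k,b)$ if
\[
  \ld(z/b)<\dim B\qquad\text{and}\qquad\td(x/k)\geq\ld(z/b).
\]
Under \eqref{eq:S}, and for a suitable $b$, every non-generic exponential point
is exceptional.

\begin{thm}
  \label{thm:exceptional}Let $V\subseteq TB$ be a minimal system, and let $k$
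  and $b$ be as above.
  \begin{enumerate}
  \item If $G=\Gm$, $V$ is dominant and $2\pi i$ is a coordinate of $b$, then
    $V$ has an exponential point that is not exceptional.
  \item If $G$ is an abelian variety, then the exceptional points are not
    Zariski dense in $V$.
  \end{enumerate}
\end{thm}

For $\Gm$, the passage from closedness to strong closedness is studied by Kirby
and Zilber \cite{KZ} under the Conjecture on Intersections with Tori; see also
the recent note of Bays \cite{Bays}. Theorem~\ref{thm:torus} assumes neither
that conjecture nor closedness. In the abelian case we follow \cite{KZ} in using
Zilber--Pink to discard unlikely intersections; for abelian varieties this is
now a theorem \cite{OpenAI,BD}. That leaves the systems whose fibres over $B$
are affine spaces, where exceptional points give intersections of the expected
dimension. We treat these with W\"ustholz's analytic subgroup theorem and a
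$p$-adic argument.

We do not prove exponential-algebraic closedness beyond the known dominant case,
and for $\Gm$ we make no claim about systems that are not dominant.

\section{Proof for tori}

The proof of Theorem~\ref{thm:torus} has four steps, the first two of which also
apply to abelian varieties.

\begin{enumerate}
\item Using \eqref{eq:S}, we reduce to finding a non-exceptional point on a
  minimal system (\S\ref{sub:minimal}).
\item We recall that a dominant system has a solution close to every period in a
  large ball (\S\ref{sub:existence}).
\item We show that, outside a proper closed subset, exceptional points satisfy
  multiplicative relations with very small exponents (\S\ref{sub:small}).
\item We find a solution that satisfies none of these relations
  (\S\ref{sub:avoid}).
\end{enumerate}

Only the first step uses \eqref{eq:S}.

\subsection{\label{sub:minimal}Reduction to minimal systems}

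This is the usual decomposition of a strong extension into minimal ones; compare
\cite{Kirby13,BK}. We give the proof because dominance has to be preserved.

\begin{prop}
  \label{prop:minimal}Assume \eqref{eq:S}. Let $\mathcal{V}$ be the class of
  rotund systems or the class of dominant systems. Suppose that every minimal
  $V\in\mathcal{V}$ has a non-exceptional exponential point for every $(k,b)$,
  where for $G=\Gm$ we only consider those $b$ having $2\pi i$ as a coordinate.
  Then Conjecture~\ref{conj:main} holds for every free $V\in\mathcal{V}$.
\end{prop}
\begin{proof}
  Let $k_{b}$ be the algebraic closure of $k_{G}(b,\exp b)$, and put
  $\delta(b)=\td(k_{b}/k_{G})-\dim\langle b\rangle$. Call $b$ \emph{strong} if
  $\delta(b,z)\geq\delta(b)$ for all $z$, that is, if
  \begin{equation}
    \td(z,\exp z/k_{b})\geq\ld(z/b)\quad\text{for all }z.\label{eq:strong}
  \end{equation}
  Since $\delta$ is bounded below, every tuple extends to a strong one. Hence
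  any finitely generated field lies in $k_{b}$ for some strong $b$, and for
  $G=\Gm$ we may take $2\pi i$ among the coordinates of $b$.

  By the \emph{span} of $b$ in $\Lie B'$ we mean the set of $w$ with
  $\ld(w/b)=0$. It consists of the rational multiples of homomorphic images of
  $b$. Say that $V$ is \emph{free over $b$} if there is no non-zero homomorphism
  $\varphi$ such that, on $V$, either $\varphi(z)$ is a constant in the span of
  $b$ or $\varphi(y)$ is the exponential of such a constant. It suffices to
  prove the following by induction on $\dim B$: if $b$ is strong and
  $V\in\mathcal{V}$ is defined over $k_{b}$ and free over $b$, then $V$ has an
  exponential point generic over $k_{b}$.

  Suppose first that $\dim\pi(V)=\dim\pi(B)$ for some $\pi$ with
  $0<\dim\pi(B)<\dim B$. Replace $V$ by a component of its preimage under a
  suitable isogeny. This preserves the hypotheses, and lets us assume that
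  $B=B_{1}\times B_{2}$ and that $\pi$ is the first projection. By induction,
  the closure of $\pi(V)$ has a generic exponential point $x_{1}=(z_{1},y_{1})$.
  Freeness over $b$ gives $\ld(z_{1}/b)=\dim B_{1}=\td(x_{1}/k_{b})$, so
  $b'=(b,z_{1})$ is again strong.

  Let $V_{2}\subseteq TB_{2}$ be a component of the fibre of $V$ over $x_{1}$.
  It has dimension $\dim B_{2}$, and if $x_{2}$ is generic in $V_{2}$ over
  $k_{b'}$, then $(x_{1},x_{2})$ is generic in $V$ over $k_{b}$. Applying the
  rotundity of $V$ to the quotients $\mathrm{id}\times\pi_{2}$ shows that
  $V_{2}$ is rotund. If $V$ is dominant, then $y_{1}$ is algebraic over
  $k_{b}(z_{1})$, so $V_{2}$ is dominant. Finally, a failure of freeness over
  $b'$ would give, after clearing denominators, a relation
  $\varphi_{2}(z_{2})-\varphi_{1}(z_{1})=\varphi_{0}(b)$ or
  $\varphi_{2}(y_{2})-\varphi_{1}(y_{1})=\exp\varphi_{0}(b)$, with
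  $\varphi_{2}\neq0$, at a generic point of $V$. This is excluded, so the
  induction hypothesis applies to $V_{2}$ and $b'$.

  Now suppose that there is no such $\pi$. If $V$ is free, then it is minimal,
  and by \eqref{eq:strong} an exponential point that is not exceptional for
  $(k_{b},b)$ is generic. If $V$ is not free, then $\pi(z)$ or $\pi(y)$ is
  constant for some simple quotient $\pi$. Then $\dim\pi(V)=\dim\pi(B)$, so
  $\pi$ is an isogeny. Thus $B$ is simple, and $V$ is $\{z_{0}\}\times B$ or
  $\Lie B\times\{\exp z_{0}\}$ for some $z_{0}$ outside the span of $b$. Hence
  $\ld(z_{0}/b)=\dim B$, and $(z_{0},\exp z_{0})$ is generic by
  \eqref{eq:strong}.
\end{proof}

\subsection{\label{sub:existence}Solutions near periods}

The next statement is essentially due to Brownawell and Masser \cite{BM} for
tori, and to Aslanyan, Kirby and Mantova \cite{AKM} for abelian varieties. Fix a
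Hermitian norm on $\Lie B$, and let $\Omega_{\R}$ be the real span of the kernel
of $\exp$.

\begin{prop}
  \label{prop:existence}Let $V$ be a dominant system and $Z\subsetneq V$ a
  closed subset. There are $v\in\Omega_{\R}$ and $\varepsilon,C>0$ with the
  following property. For all large $T$ and all $w\in\Omega_{\R}$ with
  $|w-Tv|\leq\varepsilon T$, there is an exponential point
  $(z,y)\in V\setminus Z$ with $|z-w|\leq C\log T$.
\end{prop}
\begin{proof}
  Choose a non-zero polynomial $g$ on $\Lie B$ such that, over $\{g\neq0\}$, the
  variety $V$ is a finite \'etale cover disjoint from $Z$. Since $\Omega_{\R}$
  is Zariski dense, the leading form of $g$ is non-zero at some
  $v\in\Omega_{\R}$. For small $\varepsilon$ and large $T$, the function $|g|$
  is bounded below on the ball $|z-Tv|\leq3\varepsilon T$. On this ball $V$ has
  a section $z\mapsto(z,\exp F(z))$ with $F$ holomorphic.

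  We claim that $|dF|\ll(\log T)/T$ for $|z-Tv|\leq2\varepsilon T$. For a torus,
  the functions $y_{j}^{\pm1}$ are integral over $\Cb[z,1/g]$. So
  $|\operatorname{Re}F|\ll\log T$, and the gradient estimate for harmonic
  functions gives the claim. For an abelian variety, the curves in $V$ lying
  over lines in $\Lie B$ have bounded degree with respect to a polarisation of
  $B$. So the integral of $|F'|^{2}$ over any linear disc in the ball is
  bounded, and the mean value inequality gives $|dF|\ll1/T$.

  After subtracting a period we also have $|F|\ll\log T$ on the smaller ball.
  Let $\omega$ be a period at bounded distance from $w$. Then
  $z\mapsto\omega+F(z)$ is a contraction of a ball of radius $O(\log T)$ about
  $\omega$, and its fixed point gives the required exponential point.
\end{proof}

\subsection{\label{sub:small}Reduction to small relations}

We use sequences through an ultrapower. Fix a non-principal ultrafilter on the
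natural numbers; ``almost all $i$'' and limits refer to it. The ultrapower of a
field $K$ is written $\up{K}$, and a sequence of tuples $p_{i}$ defines a tuple
$p$ in $\up{\Cb}$. We write $\td^{*}(p/k,q)$ for the value of
$\td(p_{i}/k(q_{i}))$ at almost all $i$. An algebraic relation in $\up{\Cb}$
holds at almost all $i$, so
\begin{equation}
  \td(p/k(c,q))\geq\td^{*}(p/k,q)
  \quad\text{for every tuple $c$ in }\up{k}.\label{eq:los}
\end{equation}
If $V$ is defined over a countable algebraically closed field $k$, then any
Zariski dense subset of $V$ contains a sequence that eventually leaves each
proper $k$-closed subset. Such a sequence defines a point of $V(\up{\Cb})$
generic over $k$.

We also need heights on the algebraic closure $k$ of a finitely generated field
$k_{0}$. Moriwaki \cite{Moriwaki} constructs a height
$h\colon k\to\R_{\geq0}$ from a family of absolute values satisfying the product
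formula. It has the following properties.
\begin{itemize}
\item $h(uu')\leq h(u)+h(u')$ and $h(u^{m})=|m|h(u)$ for $u,u'\in k^{\times}$
  and $m\in\Z$.
\item If $f\in k_{0}[X_{1},\dots,X_{r},Y]$ is fixed, $c\in\Z^{r}$ and
  $f(c,Y)\neq0$, then the roots of $f(c,Y)$ have height $O(\log(2+|c|))$.
\item There are only finitely many elements of bounded height and bounded degree
  over $k_{0}$.
\end{itemize}
The following lemma is classical for number fields \cite{LvdP}.

\begin{lem}
  \label{lem:relations}Let $u_{1},\dots,u_{r}\in k^{\times}$ have height at most
  $h_{0}$, where $h_{0}\geq1$, and generate an extension of $k_{0}$ of degree at
  most $D$. Then the vectors $m\in\Z^{r}$ with $u^{m}=1$ and $|m|\ll h_{0}^{r}$
  span the space of all multiplicative relations over $\Q$. The implied constant
  depends only on $k_{0}$, $D$ and $r$.
\end{lem}
\begin{proof}
  There are $\kappa>0$ and $N\geq1$ such that every element of $k^{\times}$ of
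  degree at most $D$ and height less than $\kappa$ is an $N$-th root of unity.
  The space of relations is spanned by its non-zero vectors of minimal support.
  Let $m\in\Q^{r}$ be one of them, scaled so that its largest entry in absolute
  value is $1$. Put $Q=\lceil rh_{0}/\kappa\rceil+1$. Dirichlet's theorem gives
  an integer $1\leq q\leq Q^{r}$ and $m'\in\Z^{r}$ such that all entries of
  $qm-m'$ are at most $1/Q$ in absolute value. Since $h$ extends to a seminorm
  on $k^{\times}\otimes\Q$, we get $h(u^{m'})\leq rh_{0}/Q<\kappa$. So $Nm'$ is
  a relation. It is non-zero and its support lies in that of $m$, so it is
  proportional to $m$.
\end{proof}

We now play a logarithmic upper bound for the height against the size of the
exponents, as is done in one variable in \cite[\S2.4]{Mantova}.

\begin{prop}
  \label{prop:small}In the situation of Theorem~\ref{thm:exceptional}(1), write
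  $B=\Gm^{n}$, $b\in\Cb^{s}$ and $\gamma=\exp b$. For every $\eta>0$ there is a
  closed subset $Z\subsetneq V$ such that each exceptional point $(z,y)\notin Z$
  satisfies
  \begin{equation}
    y^{m}=\gamma^{m'},\qquad 0\neq m\in\Z^{n},\quad m'\in\Z^{s},\quad
    |m|,|m'|\leq(2+|z|)^{\eta}.\label{eq:small}
  \end{equation}
\end{prop}
\begin{proof}
  Otherwise there are exceptional points $x_{i}=(z_{i},y_{i})$, satisfying no
  such relation, for which $x=(z,y)$ is generic in $V$ over $k$. We may assume
  that $d=\ld(z_{i}/b)<n$ does not depend on $i$. Choose integer matrices with
  \[
    M_{i}z_{i}=P_{i}b,\qquad M_{i}\text{ of size }(n-d)\times n
    \text{ and of rank }n-d,
  \]
  such that the maximum $H_{i}$ of the absolute values of their entries is as
  small as possible. As $V$ is free, $H_{i}\to\infty$. Let $F\subset\up{\Cb}$ be
  the algebraic closure of $k(M,P)$.

  We claim that $y$ is defined over $F$. For this claim we may change
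  coordinates on $\Gm^{n}$ so that $y^{m}\in F$ exactly when the first $g$
  entries of $m$ vanish. We must show that $g=0$.

  For almost all $i$ the point $y_{i}$ is algebraic over $k(z_{i})$, because $V$
  is dominant. Since $\td(x_{i}/k)\geq d$, the point $z_{i}$ is then generic
  over $k$ in the affine space $M_{i}z=P_{i}b$. So there are $d$ derivations of
  $\Cb$ over $k$ whose values on $z_{i}$ are linearly independent. They all kill
  $y_{i}^{M_{i}}=\gamma^{P_{i}}$. Their ultraproducts are $d$ derivations over
  $F$ that are linearly independent on $F(x)$, and $\td(x/F)=d$. Hence
  $M\cdot(dy/y)=0$ in $\Omega_{F(x)/F}$.

  The first $g$ entries of $dy/y$ are linearly independent over $F$, as one sees
  by taking residues on a normal projective model of $F(x)$. The other entries
  vanish. So the first $g$ columns of $M$ are zero, and in particular
  $g\leq d<n$. Let $\pi$ be the projection to the last $n-g$ coordinates. Then
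  $\pi(y)$ is defined over $F$, and $\pi(z)$ satisfies $n-d$ independent linear
  equations over $F$. Thus $\td(\pi x/F)\leq d-g$ and
  \[
    n-\dim\pi(V)=\td(x/k(\pi x))\geq\td(x/F(\pi x))\geq g.
  \]
  Minimality forces $g=0$, which proves the claim.

  Write $k$ as the algebraic closure of a finitely generated field $k_{0}$
  containing $\gamma$. By the claim, for almost all $i$ the coordinates of
  $y_{i}$ have bounded degree over $k_{0}$ and height $O(\log H_{i})$. By
  Lemma~\ref{lem:relations}, the relations $y_{i}^{m}=\gamma^{m'}$ are spanned
  by relations of size $O((\log H_{i})^{n+s})$. Among these we can choose $n-d$
  with linearly independent vectors $m$. Each gives
  \[
    m\cdot z_{i}=m'\cdot b+2\pi\sqrt{-1}\,m_{0},\qquad m_{0}\in\Z,\quad
    |m_{0}|\ll(\log H_{i})^{n+s}(2+|z_{i}|).
  \]
  Since $2\pi\sqrt{-1}$ is a coordinate of $b$, the minimality of $H_{i}$ yields
  \[
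    H_{i}\ll(\log H_{i})^{n+s}(2+|z_{i}|).
  \]
  Therefore $|z_{i}|\to\infty$ and $\log H_{i}\ll\log|z_{i}|$. The relations
  just found then satisfy \eqref{eq:small} for almost all $i$, a contradiction.
\end{proof}

\subsection{\label{sub:avoid}Avoiding the relations}

\begin{proof}[Proof of Theorem~\ref{thm:exceptional}(1)]
  Apply Proposition~\ref{prop:small} with $\eta=1/(3(n+s+1))$, and then
  Proposition~\ref{prop:existence} to the resulting $Z$. For large $T$, the
  exponential points so obtained have $|z|\ll T$. If such a point is
  exceptional, it satisfies one of $O(T^{(n+s)\eta})$ relations
  \eqref{eq:small}.

  Since $V$ is free, each of these relations defines a proper closed subset of
  $V$, of degree $O(T^{\eta})$ by B\'ezout's theorem. Its projection to
  $\Cb^{n}$ lies in a hypersurface of degree $O(T^{\eta})$. So there is a
  non-zero polynomial $Q$ of degree $D\ll T^{1/3}$ that vanishes at $z$ for all
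  the exceptional points in question.

  Take a cube in $\Omega_{\R}=(i\R)^{n}$, with side a fixed multiple of $T$,
  inside the ball $|w-Tv|\leq\varepsilon T$. Let $w$ maximise $|Q|$ on this
  cube. Markov's inequality gives
  $|\partial^{\alpha}Q(w)|\leq(C_{1}D^{2}/T)^{|\alpha|}|Q(w)|$ for all
  multi-indices $\alpha$. By Taylor's formula, if $|z-w|\leq C\log T$ and $T$ is
  large, then
  \[
    |Q(z)-Q(w)|\leq\bigl(e^{C_{2}D^{2}(\log T)/T}-1\bigr)|Q(w)|<|Q(w)|.
  \]
  So $Q(z)\neq0$, and the exponential point that
  Proposition~\ref{prop:existence} attaches to $w$ is not exceptional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
  Combine Theorem~\ref{thm:exceptional}(1) with Proposition~\ref{prop:minimal}
  for the class of dominant systems.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iterated}]
  The equations $z_{j+1}=y_{j}$ for $1\leq j<n$ and
  $f(z_{1},y_{1},\dots,y_{n})=0$ define a system in $T\Gm^{n}$. It projects
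  dominantly to $\Cb^{n}$ because $f$ involves $x_{n}$, and to $\Gm^{n}$ because
  $f$ involves $x_{0}$. Hence it is free, and Theorem~\ref{thm:torus} applies.
\end{proof}

\section{Proof for abelian varieties}

We prove Theorem~\ref{thm:exceptional}(2) by contradiction. Suppose that there
are exceptional points $x_{i}=(z_{i},y_{i})$ for which $x=(z,y)$ is generic in
$V$ over $k$. Put $n=\dim B$ and $\gamma=\exp b$. We may assume that
$B_{0}=\langle b\rangle$ and that $d=\ld(z_{i}/b)<n$ does not depend on $i$. Let
\[
  S_{i}=\langle z_{i},b\rangle\subseteq B\times B_{0},\qquad
  L_{i}=\{w\in\Lie B:(w,b)\in\Lie S_{i}\},
\]
and from now on let $H_{i}$ denote the identity component of $S_{i}\cap B$. Then
$\dim H_{i}=d$, the affine space $L_{i}=z_{i}+\Lie H_{i}$ is defined over $k$,
and $(y_{i},\gamma)\in S_{i}$.

Fix a finitely generated field $k_{0}$, with algebraic closure $k$, over which
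$B$, $B_{0}$, $V$, $b$, $\gamma$ and all endomorphisms of $B\times B_{0}$ are
defined. We replace it by a finite extension when needed. There are again four
steps.

\begin{enumerate}
\item Zilber--Pink and minimality force a fixed linear relation among
  sufficiently many conjugates of $y$ (\S\ref{sub:conjugates}).
\item Conjugating over $\oQ$, we reduce to algebraic $y_{i}$. We deduce that the
  equations of $S_{i}$ are algebraic functions of $y_{i}$
  (\S\ref{sub:algebraic}).
\item Conjugating over $k_{0}$, we bound the degree of $y_{i}$
  (\S\ref{sub:degree}).
\item The points $y_{i}$ then accumulate $p$-adically, which contradicts Ax's
  theorem (\S\ref{sub:padic}).
\end{enumerate}

\subsection{\label{sub:conjugates}Relations among conjugates}

The following theorem is proved over $\oQ$ in \cite[Thm.~1.1]{OpenAI}. It
extends to other fields by the work of Barroero and Dill \cite[Thm.~1.5]{BD}.

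\begin{thm}[Zilber--Pink for abelian varieties]
  \label{thm:ZP}Let $X$ be an irreducible subvariety of an abelian variety over
  an algebraically closed field of characteristic $0$, and let $S$ be the
  smallest torsion coset containing $X$. There is a proper closed subset of $X$
  that contains every irreducible $Y\subseteq X\cap S'$, where $S'\subseteq S$
  is a torsion coset and $\dim Y>\dim X+\dim S'-\dim S$.
\end{thm}

For a point $p$ of an abelian variety, with coordinates in $\Cb$ or in
$\up{\Cb}$, let $\rk(p)$ be the dimension of the Zariski closure of $\Z p$. Put
$\rk(p/q)=\rk(p,q)-\rk(q)$. By Poincar\'e reducibility, $\rk(p/q)$ is the
dimension of the smallest abelian subvariety modulo which a non-zero multiple of
$p$ is a homomorphic image of $q$. Let $\rk^{*}(p)$ be the value of $\rk(p_{i})$
at almost all $i$, and define $\rk^{*}(p/q)$ likewise.

\begin{cor}
  \label{cor:ZP}Let $p$ be a $\up{\Cb}$-point of an abelian variety defined over
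  an algebraically closed field $k'\subseteq\Cb$. Then
  \[
    e(p):=\td(p/k')-\td^{*}(p/k')-\rk(p)+\rk^{*}(p)\geq0.
  \]
\end{cor}
\begin{proof}
  Let $X$ and $Y_{i}$ be the loci of $p$ and $p_{i}$ over $k'$. The smallest
  torsion cosets containing them have dimensions $\rk(p)$ and $\rk(p_{i})$. For
  almost all $i$, the variety $Y_{i}$ lies in $X$ but not in the closed subset
  given by Theorem~\ref{thm:ZP}. This is the stated inequality.
\end{proof}

Each $S_{i}$ is the image of an endomorphism of $B\times B_{0}$. Let
$c_{i}\in\Z^{s}$ be the coordinates of such an endomorphism in a fixed basis of
the endomorphism ring, and put $N=(n+1)(s+1)$.

Suppose that we are given automorphisms $\sigma_{ji}$ of $\Cb$, for
$1\leq j\leq N$, whose restrictions to $k_{0}$ do not depend on $i$. We mark
conjugates with a superscript $(j)$. Thus $V^{(j)}$, $B^{(j)}$ and
$\gamma^{(j)}$ are defined over $\Cb$, while $x^{(j)}$ is the $\up{\Cb}$-point
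given by the sequence $\sigma_{ji}(x_{i})$. Let $k'$ be the algebraic closure of
the compositum of the fields $k^{(j)}=\sigma_{ji}(k)$.

\begin{prop}
  \label{prop:conjugates}Assume that for all $i$ and $j$ the point $x_{i}^{(j)}$
  is algebraically independent from $k'(x_{i}^{(1)},\dots,x_{i}^{(j-1)})$ over
  $k^{(j)}$. Then for some $j$
  \[
    \rk(y^{(j)}/\gamma^{(1)},\dots,\gamma^{(N)},y^{(1)},\dots,y^{(j-1)})=0.
  \]
\end{prop}
\begin{proof}
  First, $x^{(j)}$ is generic in $V^{(j)}$ over $k'$. Indeed, by independence, a
  proper $k'$-closed subset containing $x_{i}^{(j)}$ contains its locus over
  $k^{(j)}$. If this happened for almost all $i$, the closure of the union of
  these loci would be a proper $k^{(j)}$-closed subset. Its conjugates over
  $\sigma_{ji}(k_{0})$ would then give a proper $k_{0}$-closed subset of $V$
  containing almost all $x_{i}$, which is impossible.

  Put $p_{j}=(\gamma^{(1)},\dots,\gamma^{(N)},y^{(1)},\dots,y^{(j)})$. We have
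  $e(p_{0})=0$ and $e(p_{N})\geq0$. The increments $e(p_{j})-e(p_{j-1})$ are
  integers, and they are at most $n$ because
  $\rk^{*}(y^{(j)}/p_{j-1})\leq\rk(y^{(j)}/p_{j-1})$. So at least $s+1$ of them
  are non-negative. On the other hand, $\td(c/k'(p_{j}))$ drops at most $s$
  times. Hence there is a $j$ such that $e(p_{j})\geq e(p_{j-1})$ and
  \[
    \td(y^{(j)}/F)=\td(y^{(j)}/k'(p_{j-1})),\qquad\text{where }F=k'(c,p_{j-1}).
  \]

  Let $A\subseteq B^{(j)}$ be the smallest abelian subvariety such that
  $\rk(\pi y^{(j)}/p_{j-1})=0$, where $\pi$ is the quotient by $A$. Put
  $g=\dim A=\rk(y^{(j)}/p_{j-1})$, and let $a$ be the dimension of
  $A\cap H_{i}^{(j)}$ for almost all $i$. We must show that $g=0$.

  Since $(y_{i}^{(j)},\gamma^{(j)})\in S_{i}^{(j)}$, we have
  \[
    \rk^{*}(y^{(j)}/p_{j-1})\leq\rk^{*}(y^{(j)}/\gamma^{(j)},\pi y^{(j)})\leq a.
  \]
  The choice of $j$ therefore gives
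  \[
    \td(y^{(j)}/F)\geq\td^{*}(y^{(j)}/k',p_{j-1})+g-a.
  \]
  By \eqref{eq:los}, also
  $\td(z^{(j)}/F(y^{(j)}))\geq\td^{*}(z^{(j)}/k',p_{j})$. Add these two
  inequalities, and use independence together with $\td(x_{i}/k)\geq d$. We get
  \begin{equation}
    \td(x^{(j)}/F)\geq d+g-a.\label{eq:lower}
  \end{equation}

  The affine space $L^{(j)}$ is defined over $k'(c)$, and its image under $\pi$
  has dimension $d-a$. Moreover $\pi y^{(j)}$ is algebraic over $F$. So
  $\td(\pi x^{(j)}/F)\leq d-a$, and by \eqref{eq:lower}
  \[
    n-\dim\pi(V^{(j)})\geq\td(x^{(j)}/F(\pi x^{(j)}))\geq g.
  \]
  Minimality is preserved by conjugation, so $g=0$ or $g=n$.

  If $g=n$, then $a=d$, and \eqref{eq:lower} says that $x^{(j)}$ is generic in
  $V^{(j)}$ over $F$. Then $V\subseteq L_{i}\times B$ for almost all $i$. So $z$
  is constant on $V$ modulo $\Lie H_{i}$, contrary to freeness. Hence $g=0$.
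\end{proof}

\subsection{\label{sub:algebraic}Reduction to algebraic points}

\begin{prop}
  \label{prop:algebraic}We may assume that $B$, $B_{0}$, $\gamma$ and all the
  $y_{i}$ are defined over $\oQ$.
\end{prop}
\begin{proof}
  Let $K$ be the algebraic closure of the countable field generated by $k$ and
  all the $x_{i}$. Choose automorphisms $\sigma_{j}$ of $\Cb$ over $\oQ$ such
  that the fields $K_{j}=\sigma_{j}(K)$ are algebraically independent over
  $\oQ$. Proposition~\ref{prop:conjugates}, with $\sigma_{ji}=\sigma_{j}$, gives
  an index $j$ and a relation
  \[
    m\,y^{(j)}-\varphi^{(j)}(\gamma^{(j)})=\psi(q).
  \]
  Here $m\geq1$ and $\varphi\colon B_{0}\to B$ is a homomorphism. The tuple $q$
  consists of points $\gamma^{(l)}$ and $y^{(l)}$ with $l\neq j$, and $\psi$ is
  a homomorphism on the corresponding product $B'$. Both $B'$ and the $q_{i}$
  are defined over the algebraic closure $K'$ of the compositum of the $K_{l}$
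  with $l\neq j$, and $K_{j}\cap K'=\oQ$.

  Since $V$ is free, $\psi$ is surjective. So $B^{(j)}$ has a model over $K'$ as
  well as over $K_{j}$. For any polarisation, its moduli point is defined over
  both fields, hence over $\oQ$. We may therefore take $B=B^{(j)}$ to be defined
  over $\oQ$. Then $\psi$ is defined over $K'$, so for almost all $i$ the two
  sides of the relation lie in $B(K_{j})\cap B(K')=B(\oQ)$. Applying
  $\sigma_{j}^{-1}$ gives $my_{i}-\varphi(\gamma)\in B(\oQ)$.

  Put $w=\varphi(b)/m$, and subtract $(w,\exp w)$ from $V$ and from the $x_{i}$.
  This preserves all our assumptions. After discarding a negligible set of
  indices, we now have $y_{i}\in B(\oQ)$.

  Consider the abelian subvarieties of $B_{0}$ for which the quotient, together
  with the image of $\gamma$, has a model over $\oQ$. The identity component of
  an intersection of two of them is another one, so there is a smallest one,
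  $A_{0}$. For each $i$ there are $m_{i}\geq1$ and a homomorphism
  $\theta_{i}\colon B_{0}\to B/H_{i}$ with $\theta_{i}(b)=m_{i}z_{i}$ modulo
  $\Lie H_{i}$. Both $\theta_{i}(B_{0})$ and $\theta_{i}(\gamma)$ are defined
  over $\oQ$, so $\theta_{i}$ kills $A_{0}$. Thus replacing $b$ by its image in
  $\Lie(B_{0}/A_{0})$ does not change $\ld(z_{i}/b)$.
\end{proof}

Choose coordinates on $\Lie B$ and $\Lie B_{0}$ defined over $\oQ$, and write
\[
  \Lie S_{i}=\{(w,w'):M_{i}w=P_{i}w'\},
\]
where $M_{i}$ is in reduced row echelon form, with $n-d$ rows and rank $n-d$.
The matrices $M_{i}$ and $P_{i}$ are unique, so their entries are algebraic.

\begin{thm}[W\"ustholz \cite{Wustholz}; see {\cite[Ch.~6]{HW}}]
  \label{thm:wustholz}Let $A$ be an abelian variety over $\oQ$, and let
  $u\in\Lie A(\Cb)$ satisfy $\exp u\in A(\oQ)$. The smallest subspace defined
  over $\oQ$ that contains $u$ is the Lie algebra of an abelian subvariety.
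\end{thm}

Since $\langle b\rangle=B_{0}$, the coordinates of $b$ are therefore linearly
independent over $\oQ$. We use this to turn the coefficients of the relations
into algebraic functions of $y$. Mantova and Zannier use Baker's theorem in the
same way in \cite[Appendix]{Mantova}.

\begin{prop}
  \label{prop:functions}We have $\td(y/\oQ)=n-d$, and the entries of $M$ and $P$
  are algebraic over $\oQ(y)$.
\end{prop}
\begin{proof}
  As $y_{i}$ is algebraic and $\td(x_{i}/k)\geq d$, the point $z_{i}$ is generic
  in $L_{i}$ over $k$. So $L_{i}\times\{y_{i}\}\subseteq V$. Thus the fibre of
  $V$ over $y$ contains $L$. This fibre has pure dimension $n-\td(y/k)$.

  By freeness $\rk(y/\gamma)=n$, whereas $\rk^{*}(y/\gamma)\leq d$.
  Corollary~\ref{cor:ZP}, applied to $(y,\gamma)$, gives $\td(y/k)\geq n-d$.
  Hence equality holds, and $L$ is an irreducible component of the fibre. So $L$
  is defined over the algebraic closure of $k(y)$. In other words, the entries
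  of $M$ and of $Pb$ are algebraic over $k(y)$.

  The fields $k$ and $\up{\oQ}$ are linearly disjoint over $\oQ$, since a linear
  relation in the ultrapower holds at almost all $i$. In particular
  $\td(y/\oQ)=\td(y/k)$. Let $\partial$ be a derivation of $\up{\oQ}$ over
  $\oQ(y)$. It extends to a derivation of the compositum that kills $k$, and
  this extension kills $M$ and $Pb$. So $(\partial P)b=0$. The coordinates of
  $b$ remain linearly independent over $\up{\oQ}$, hence $\partial P=0$. As
  $\partial$ was arbitrary, $M$ and $P$ are algebraic over $\oQ(y)$.
\end{proof}

\subsection{\label{sub:degree}Reduction to bounded degree}

\begin{prop}
  \label{prop:degree}There is $D$ such that almost all $y_{i}$ are defined over
  number fields of degree at most $D$.
\end{prop}
\begin{proof}
  Suppose not. Since $k_{0}\cap\oQ$ is a number field, the size of the Galois
  orbit of $y_{i}$ over $k_{0}$ tends to infinity. So the ultraproduct of these
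  orbits is uncountable. For a given $q$, only countably many $p\in B(\up{\Cb})$
  satisfy $\rk(p/q)=0$. Hence we can choose $y^{(1)},\dots,y^{(N)}$ successively
  in that ultraproduct so that
  \[
    \rk(y^{(j)}/\gamma,y^{(1)},\dots,y^{(j-1)})>0\quad\text{for all }j.
  \]
  Take elements of $\mathrm{Gal}(k/k_{0})$ sending $y_{i}$ to $y_{i}^{(j)}$.
  Extend them to automorphisms $\sigma_{ji}$ of $\Cb$ in such a way that, for
  each $i$, the $N$ points $\sigma_{ji}(z_{i})$ are algebraically independent
  from one another over $k$. Then $\gamma^{(j)}=\gamma$ and $k'=k$, and we
  contradict Proposition~\ref{prop:conjugates}.
\end{proof}

\subsection{\label{sub:padic}Non-density}

The last step is in the spirit of the methods of Skolem and Chabauty. We replace
the complex logarithm by the $p$-adic one, which has no periods and is defined
on a compact group. We need the following form of Ax's theorem.

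\begin{thm}[Ax \cite{Ax}, Kirby \cite{Kirby09}]
  \label{thm:ax}Let $F$ be a field of characteristic $0$ with a set of
  derivations whose common field of constants is $C$. Let $B$ be an abelian
  variety over $C$, and let $(\xi,y)\in TB(F)$. Suppose that, for each
  derivation $\partial$ in the set, $\partial\xi$ is the logarithmic derivative
  of $y$. If $\td(\xi,y/C)\leq\dim B$ and $B\neq0$, then the image of $y$ in
  some non-zero quotient of $B$ is algebraic over $C$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:exceptional}(2)]
  Let $K$ be a number field over which $B$, $B_{0}$, $\gamma$, the endomorphisms
  of $B\times B_{0}$ and our coordinates are defined. Then $S_{i}$, $M_{i}$ and
  $P_{i}$ are defined over $K$. Fix a prime $p$ and an embedding
  $\oQ\subset\oQ_{p}$. The field $\Q_{p}$ has only finitely many extensions of
  each degree. So by Proposition~\ref{prop:degree} there is a finite extension
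  $E\supseteq K$ of $\Q_{p}$ with $y_{i}\in B(E)$ for almost all $i$.

  The $p$-adic logarithm $\log\colon B(E)\to\Lie B(E)$ is a locally analytic
  homomorphism, functorial in $B$. Put $\xi_{i}=\log y_{i}$. Since
  $(y_{i},\gamma)\in S_{i}(E)$, we have
  \[
    M_{i}\xi_{i}=P_{i}\log\gamma.
  \]
  In $\up{E}$ these are $n-d$ independent linear equations for $\xi$, with
  coefficients in $E(M,P)$. By Proposition~\ref{prop:functions},
  \begin{equation}
    \td(\xi,y/E)\leq(n-d)+d=n.\label{eq:upper}
  \end{equation}

  As $B(E)$ is compact, the $y_{i}$ converge along the ultrafilter to some
  $y_{\infty}\in B(E)$. Take a closed polydisc about $y_{\infty}$ on which
  $\log$ and the coordinates of an affine chart of $B$ are given by elements of
  the Tate algebra $E\langle t_{1},\dots,t_{n}\rangle$. Evaluation at the
  $y_{i}$ maps this algebra to $\up{E}$. Its image $R$ is an affinoid domain
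  containing the coordinates of $\xi$ and $y$.

  By Noether normalisation \cite[\S6.1.2]{BGR}, $R$ is finite over a Tate
  algebra $E\langle u_{1},\dots,u_{r}\rangle$ with $r\geq0$. The derivations
  $\partial/\partial u_{l}$ extend uniquely to the fraction field $F$ of $R$.
  Their common constants are algebraic over $E$, as one sees by differentiating
  minimal polynomials. Each of these derivations maps $R$ into a finitely
  generated $R$-module, so it is continuous and obeys the chain rule for
  convergent power series. Since $d\log$ is the invariant differential of $B$,
  the derivatives of $\xi$ are the logarithmic derivatives of $y$.

  By \eqref{eq:upper} and Theorem~\ref{thm:ax}, there is a non-zero quotient
  $\pi$ of $B$ such that $\pi(y)$ is algebraic over $E$. A polynomial over $E$
  has finitely many roots, so $\pi(y_{i})$ takes the same value for almost all
  $i$. As $x$ is generic in $V$, the function $\pi(y)$ is constant on $V$. This
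  contradicts freeness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
  By Theorem~\ref{thm:exceptional}(2), a minimal system whose exponential points
  are Zariski dense has a non-exceptional one, for every $(k,b)$. Density holds
  for dominant systems by Proposition~\ref{prop:existence}, and for all minimal
  systems under exponential-algebraic closedness. Both assertions now follow
  from Proposition~\ref{prop:minimal}.
\end{proof}

\end{document}
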